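\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\proj}[1]{|#1\rangle\!\langle#1|}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\QIP}{\mathsf{QIP}}
\newcommand{\qq}{\textnormal{qq-}\mathsf{QAM}}
\newcommand{\coqq}{\textnormal{co-qq-}\mathsf{QAM}}
\newcommand{\QSZK}{\mathsf{QSZK}}
\newcommand{\step}[1]{\medskip\noindent\underline{\textit{#1}}}

\title{Removing Private Coins from\\ Two-Message Quantum Interactive Proofs}
\author{Claude}
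\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a two-message quantum interactive proof, the verifier sends part of an entangled state of its choice and then tests the prover's reply. We show that the state can always be taken to be a collection of EPR pairs:
\[
  \QIP(2)=\qq .
\]
This is a two-message quantum analogue of the Goldwasser--Sipser theorem on private and public coins. It gives $\QSZK\subseteq\qq\cap\coqq$, answering a question of Le Gall, Liu, and Wang. It also shows that approximating the maximum output entropy of a channel is $\QIP(2)$-complete.

The proof combines a first-order expansion with a variant of the head--tail surrogate used by He, Myrisiotis, Nie, and Wan for the trace distance between product states. EPR pairs let a prover certify lower bounds on trace norms. We detect the value of an arbitrary verifier in the first-order term of such a norm, which leaves a zeroth-order term to be subtracted. A head--tail identity rewrites the subtracted term as a constant minus a positive combination of other trace norms, so that only lower bounds remain to be certified.
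\end{abstract}

\section{Introduction}

Does a verifier gain anything by keeping secrets from the prover? For classical interactive proofs it does not. Goldwasser and Sipser~\cite{GS86} showed how to make the verifier's coins public, and together with round reduction~\cite{BM88} this gives $\mathsf{IP}(2)=\mathsf{AM}$.

The secret of a quantum verifier is the part of its state that it does not send. If that part has density matrix $\xi$, the largest acceptance probability of a two-message protocol is
\begin{equation}\label{eq:value}
  \max_\zeta F\bigl(\xi,\Phi(\zeta)\bigr)^2,
\end{equation}
where $F$ is the fidelity and the channel $\Phi$ runs the verifier's final test backwards. These protocols define $\QIP(2)$. The quantum counterpart of a public coin is an EPR pair. Kobayashi, Le Gall, and Nishimura~\cite{KLN19} introduced the class $\qq$ (quantum question, quantum answer), in which the verifier may only send halves of EPR pairs. In \eqref{eq:value}, this forces $\xi$ to be maximally mixed.

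The inclusion $\qq\subseteq\QIP(2)$ is immediate. To our knowledge the converse has remained open, even for quantum statistical zero knowledge, a subclass of $\QIP(2)$. Liu~\cite{Liu23} asks whether $\QSZK$ has two-message proofs with such a restricted first message. Le Gall, Liu, and Wang~\cite[Question~(a)]{LLW25} ask specifically about the bound $\qq\cap\coqq$.

The classical proof indicates where the difficulty lies. There the prover shows that a set is large by exhibiting an element with a prescribed hash value, and the verifier checks membership by rerunning its own computation. In the quantum setting the set becomes the support of $\xi$. The verifier can test a purification of the whole state $\xi$, but it has no evident test for a single vector of the support. Nor can it ask for two purifications of one register, one for $\xi$ and one for $\Phi(\zeta)$. The two states have to be compared in some other way.

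\subsection{Our Results}

\begin{theorem}[Main theorem]\label{thm:main}
$\QIP(2)=\qq$.
\end{theorem}

\begin{theorem}[Informal statement of the consequences]
The class $\QSZK$ is contained in $\qq\cap\coqq$. Approximating the maximum output entropy of a channel is $\QIP(2)$-complete. Estimating the fidelity between a given state and the maximally mixed state, to inverse-polynomial accuracy, is $\QSZK$-hard.
\end{theorem}

Both results are unconditional. The transformation adds no message and has polynomial overhead. It uses the description of the verifier's circuit, because it also runs the complex conjugate circuit. We do not claim that it preserves zero knowledge.

\subsection{Technical Overview}

Write $\xi=AA^*$ and $\Phi(\zeta)=BB^*$, so that the fidelity in \eqref{eq:value} is $\norm{A^*B}_1$. A verifier with EPR pairs has $A=I/\sqrt d$. It can therefore check a lower bound on the normalized trace norm of a matrix whose entries are the amplitudes of a state. It can also check positive combinations of such norms. We can arrange matrices of amplitudes in blocks, but we have no efficient way to multiply them.

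Our approach has parallels with that of He, Myrisiotis, Nie, and Wan~\cite{HMNW26}. To approximate the trace distance between product states, they isolate a first-order term in an expansion of purifications. They then replace its trace norm by a surrogate that has a linear cost on a head and a quadratic cost on a tail. Our expansion resembles their first step, and we use a version of their surrogate that needs no product structure.

\paragraph{Finding the fidelity in a first-order term.}
For a scale $t>0$ and a small $\eps$, we show that
\[
  \norm{\begin{pmatrix}\sqrt t\,I&\eps B\\ A^*&0\end{pmatrix}}_1
  =\norm{\begin{pmatrix}\sqrt t\,I\\ A^*\end{pmatrix}}_1
  +\eps\norm{(tI+A^*A)^{-1/2}A^*B}_1+O\!\left(\frac{\eps^2}{\sqrt t}\right).
\]
The matrix on the left contains no product, yet $A^*B$ appears on the right. The identity block would carry almost all of the amplitude, so we first hash the space down to dimension $\poly(n)/t$. Summed over dyadic scales, the rescaled first-order terms are bounded below by a constant when the fidelity is near one. They are small when it is near zero.

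\paragraph{Reversing the sign of a trace norm.}
To see the first-order term, the verifier must subtract the much larger zeroth-order term. This requires an \emph{upper} bound on a trace norm. For $\norm X_2=1$ with singular values $a_i$, the head--tail surrogate satisfies
\[
  \min_{X=U+V}\left\{\norm U_1+\frac{\norm V_2^2}{2u}\right\}
  =\frac1{2u}-\frac1u\int_u^1\sum_i(a_i-s)_+\,ds .
\]
For small $u$, the left side approximates $\norm X_1$. The head $\sum_i(a_i-s)_+$ enters the right side with a minus sign. It involves at most $s^{-2}$ singular values, so it survives hashing to dimension $\poly(n)/s^2$. Up to a known additive constant, it is half the trace norm of
$\left(\begin{smallmatrix}sI&X\\X^*&sI\end{smallmatrix}\right)$.
Thus an upper bound on one trace norm follows from lower bounds on polynomially many others.

\paragraph{Completing the protocol.}
After this substitution, all coefficients are positive and polynomially bounded. A labelled mixture combines the terms into one fidelity with the maximally mixed state. This gives an inverse-polynomial gap, which parallel repetition amplifies.

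\subsection{Related Works}

\paragraph{Classical public coins.}
We take from Goldwasser and Sipser~\cite{GS86} the use of hashing and the grouping of probabilities into dyadic ranges. The difference between certifying lower and upper bounds is also familiar classically. The set upper-bound protocol of Fortnow~\cite{For87} and Aiello and H\aa stad~\cite{AH91} relies on a secret sample.

\paragraph{Quantum public coins.}
With three messages, a classical public coin already gives all of $\QIP$, as shown by Marriott and Watrous~\cite{MW05}. Their argument needs an opening message from the prover. The closest work to ours is~\cite{KLN19}, which gives complete problems and a collapse theorem for $\qq$; our final test is their protocol for closeness to the maximally mixed state. Non-interactive quantum statistical zero knowledge~\cite{Kob03} lies in $\qq$ by definition. For $\QSZK$, Watrous~\cite{Wat02} proved the bound $\QIP(2)\cap\textnormal{co-}\QIP(2)$, and~\cite{LLW25} showed that a linear-space honest prover suffices.

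\paragraph{Recent transformations of proof systems.}
Liu and Vidick~\cite{LV26} obtain perfect completeness for one- and two-message quantum proof systems. Hu and Liu~\cite{HL26} approximate the trace distance by a signed combination of quantum Jensen--Shannon divergences and reduce to entropy difference. Negative coefficients are harmless in that reduction. Here they are the main obstacle.

\paragraph{Matrix and sketching methods.}
The surrogate of~\cite{HMNW26} takes a square root of its tail cost and is accurate up to a constant factor. We need additive accuracy and omit the square root. The result is the Moreau envelope of the trace norm, also known as the Huber function, whose minimizer is singular value thresholding~\cite{CCS10}. No theorem of~\cite{HMNW26} is used as a black box. Our hash is CountSketch~\cite{CCF04}, applied coherently. Its second-moment bound is standard in numerical linear algebra~\cite{CW13}.

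\subsection{Organization}

Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:protocol} constructs the protocol and proves Theorem~\ref{thm:main}. Section~\ref{sec:consequences} derives the consequences, and Section~\ref{sec:conclusion} lists what remains open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notions and Tools for Quantum Proof Systems}

We write $\norm\cdot_1$ and $\norm\cdot_2$ for the trace and Frobenius norms, and $F(\rho,\sigma)=\norm{\sqrt\rho\sqrt\sigma}_1$. For a matrix $A$, put $\ket A=\sum_{x,y}A_{xy}\ket x\ket y$. The first register has marginal $AA^*$, and we call $A$ a \emph{purification matrix} of $AA^*$. Uhlmann's theorem~\cite{Wat18} gives
\[
  F(AA^*,BB^*)=\norm{A^*B}_1 .
\]
If $A$ is a square purification matrix of $\xi$, it also shows that every state $\sigma$ has a square purification matrix $B$ with $\norm{A-B}_2^2=2-2F(\xi,\sigma)$.

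For a state $\omega$ of dimension $d$ and a channel $\Phi$, define
\[
  \varphi(\omega)=F(\omega,I/d)=\frac{\Tr\sqrt\omega}{\sqrt d},
  \qquad
  \varphi(\Phi)=\max_\zeta\varphi(\Phi(\zeta)).
\]
We regard a state as a channel with no input.

States and channels are given by circuits. Intermediate circuits may use any gates on a constant number of qubits whose entries are efficiently computable. We compile to a fixed universal gate set only at the end.

A \emph{two-message verifier} prepares a pure state on registers $\mathsf{VM}$, sends $\mathsf M$, and receives a register $\mathsf M'$. It applies a unitary $U$ to $\mathsf{VM'}$ and accepts if some designated qubits are all zero. Its \emph{value} is its maximum acceptance probability. A promise problem is in $\QIP(2)$ if a polynomial-time uniform family of verifiers has value at least $2/3$ on yes-instances and at most $1/3$ on no-instances. It is in $\qq$ if, in addition, $\mathsf M$ consists of halves of EPR pairs whose other halves the verifier keeps.

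The following formula is standard~\cite{KW00,KLN19}.

\begin{lemma}[Value of a verifier]\label{lem:value}
Let $\xi$ be the initial marginal on $\mathsf V$. Let $\Phi$ take the non-designated qubits as input, set the designated qubits to zero, apply $U^*$, and discard $\mathsf M'$. Then the value is $\max_\zeta F(\xi,\Phi(\zeta))^2$. In particular, a circuit for a channel $\Lambda$ yields a $\qq$ verifier of value $\varphi(\Lambda)^2$.
\end{lemma}

\begin{lemma}[Error reduction~\cite{JUW09,KLN19}]\label{lem:amplify}
Suppose a promise problem has two-message verifiers with polynomial-time computable completeness and soundness thresholds that differ by an inverse polynomial. Then it has two-message verifiers with completeness $1-2^{-|x|}$ and soundness $2^{-|x|}$ on input $x$. The new verifier runs copies of the old one in parallel and applies a classical rule to the outcomes, so the $\qq$ form is preserved.
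\end{lemma}

\begin{lemma}[Positive combinations]\label{lem:mix}
Given channels $\Phi_1,\dots,\Phi_K$, efficiently computable weights $w_k>0$ with sum $R$, and an integer $r$ in unary, one can construct in polynomial time a channel $\Lambda$ with
\[
  \Bigl|\varphi(\Lambda)-\frac1R\sum_kw_k\varphi(\Phi_k)\Bigr|\le2^{-r}.
\]
If every $\Phi_k$ is a state, then so is $\Lambda$.
\end{lemma}

Lemmas~\ref{lem:value} and~\ref{lem:mix} are proved in Appendix~\ref{app:prelim}, as are the two lemmas below.

\subsection{Random Matrices and the Sketching Estimate}

Let $M=(M_g)$ be a random matrix with $d$ rows, where $g$ is uniform in a set $\Gamma=\{0,1\}^q$ of labels. Put
\[
  \nu(M)=\E\norm{M_g}_2^2,
  \qquad
  \omega[M]=\frac1{|\Gamma|\,\nu(M)}\sum_g\proj g\otimes M_gM_g^* .
\]
Taking the square root block by block gives
\begin{equation}\label{eq:labelled}
  \varphi(\omega[M])=\frac{\E\norm{M_g}_1}{\sqrt{d\,\nu(M)}} .
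\end{equation}
We call $M$ \emph{preparable} if its dimensions are powers of two, $\nu(M)$ is known, and we have a polynomial-size circuit preparing
\[
  \bigl(|\Gamma|\,\nu(M)\bigr)^{-1/2}\sum_g\ket g\ket{M_g}
\]
with all work qubits returned to zero. Copying $g$ and discarding the copy and the column register then prepares $\omega[M]$.

\begin{lemma}[Block matrices]\label{lem:blocks}
Efficiently computable positive multiples of the identity are preparable. Preparability is preserved by taking adjoints, by padding with zero rows, and by forming a $2\times1$ or $2\times2$ block matrix from blocks of equal size with a common label.
\end{lemma}

\begin{lemma}[Coherent sketch]\label{lem:sketch}
Let $N\ge2$ and $D\ge1$ be powers of two. There is a random real $D\times N$ matrix $G$, called a \emph{sketch}, such that $\E\,G^*G=I$ and, for all fixed matrices $W,Y,Z$ of compatible sizes,
\begin{align}
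  \E\abs{\Tr\bigl(W(G^*G-I)\bigr)}^2&\le\frac2D\norm W_2^2,\label{eq:sketch-trace}\\
  \E\norm{Y(G^*G-I)Z}_2^2&\le\frac2D\norm Y_2^2\norm Z_2^2.\label{eq:sketch-product}
\end{align}
The isometry $\ket v\mapsto|\Gamma|^{-1/2}\sum_g\ket g\otimes G_g\ket v$ has a circuit of size $\poly(\log N,\log D)$.
\end{lemma}

Suppose a circuit prepares $\ket X$, and $G,H$ are independent sketches. Applying the two isometries to the two registers shows that $GXH^*$ is preparable, with $\nu=1$. Here we use that $H$ is real.

\section{A Public-Coin Protocol}\label{sec:protocol}

The input to our reduction is a circuit for a channel $\Phi$ with $n\ge1$ output qubits and a circuit preparing $\ket A$, where $A$ is $2^n\times2^n$. Put $\xi=AA^*$. The output is a channel $\Lambda$ such that $\varphi(\Lambda)$ reveals whether $\max_\zeta F(\xi,\Phi(\zeta))$ is near one or near zero.

\paragraph{Protocol construction.}
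Algorithm~\ref{alg:protocol} summarizes the four steps.

\begin{algorithm}[t]
\caption{A public-coin verifier for $(\xi,\Phi)$}\label{alg:protocol}
\begin{algorithmic}[1]
\Require Circuits for $\ket A$ and $\Phi$
\State Set $\eps,L,\alpha,\beta,\delta$ as in Step 1
\For{$j=0,\dots,n$}
  \State Construct the state $\pi_j$ and the channel $\Phi_j$ in \eqref{eq:pi-phi}
  \State Apply Theorem~\ref{thm:reverse} to $\pi_j$, obtaining states $\omega_{jk}$ and weights $w_{jk}$
\EndFor
\State Combine all $\Phi_j$ and $\omega_{jk}$ into the channel $\Lambda$ in \eqref{eq:lambda}
\State Create one EPR pair per output qubit of $\Lambda$, and send one half of each
\State Receive the environment register of $\Lambda$
\State Run the circuit of $\Lambda$ backwards, and accept if its ancillas are zero
\end{algorithmic}
\end{algorithm}

\step{Step 1: parameters.}
Set $\eps=1/(1000(n+1))$, and let $L$ be the least power of two with $L\ge2/\eps^2$. Put
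\[
  \alpha=\frac{\sqrt{2L(L+1+\eps^2)}}{\eps},\qquad
  \beta=\frac{\sqrt{2L(L+1)}}{\eps},\qquad
  \delta=\frac{\eps^2}{2L}.
\]
Then $\beta\delta\le\eps$, and $L,\alpha,\beta,1/\delta$ are polynomially bounded in $n$.

\step{Step 2: the first-order channels.}
For $j=0,\dots,n$, let $t=2^{-j}$. Take independent sketches $G$ with $L/t$ rows and $H$ with $1/t$ rows, and let $g$ be their joint label. For an input $\zeta$, let $B$ be a square purification matrix of $\Phi(\zeta)$. Define
\begin{equation}\label{eq:blocks}
  A_g=GAH^*,\quad
  P_g=\begin{pmatrix}\sqrt t\,I_{L/t}\\A_g^*\end{pmatrix},\quad
  W_g=\begin{pmatrix}GB\\0\end{pmatrix},\quad
  Q_g=\begin{pmatrix}P_g&\eps W_g\end{pmatrix}.
\end{equation}
The lower blocks are padded with zeros so that $P_g,W_g,Q_g$ have $2L/t$ rows. Then $\nu(P)=L+1$, $\nu(W)=1$, and $\nu(Q)=L+1+\eps^2$. Set
\begin{equation}\label{eq:pi-phi}
  \pi_j=\omega[P],\qquad
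  \Phi_j(\zeta)=\omega[Q]=\frac{(L+1)\pi_j+\eps^2\omega[W]}{L+1+\eps^2}.
\end{equation}
Lemmas~\ref{lem:blocks} and~\ref{lem:sketch} give a circuit for $\pi_j$. To obtain $\omega[W]$ from $\Phi(\zeta)$, apply the sketch isometry for $G$, measure its label, and append a uniform label for $H$ and a zero qubit for the block index. Hence $\Phi_j$ is a channel with a polynomial-size circuit. It does not depend on the choice of $B$.

\step{Step 3: sign reversal.}
Apply Theorem~\ref{thm:reverse} below to each $\pi_j$ with accuracy $\delta$. It gives states $\omega_{jk}$ and positive numbers $c_j,w_{jk}$ with
\begin{equation}\label{eq:reversed}
  \Bigl|\varphi(\pi_j)-c_j+\sum_kw_{jk}\varphi(\omega_{jk})\Bigr|\le\delta .
\end{equation}

\step{Step 4: assembly.}
Let $R=(n+1)\alpha+\beta\sum_{j,k}w_{jk}$ and $c=\beta\sum_jc_j$. Use Lemma~\ref{lem:mix} to construct $\Lambda$ with
\begin{equation}\label{eq:lambda}
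  \Bigl|R\,\varphi(\Lambda)-\alpha\sum_j\varphi(\Phi_j)-\beta\sum_{j,k}w_{jk}\varphi(\omega_{jk})\Bigr|\le10^{-3}.
\end{equation}

\paragraph{Analysis roadmap.}
Section~\ref{sec:first} identifies $\alpha\varphi(\Phi_j(\zeta))-\beta\varphi(\pi_j)$ with a first-order term. Section~\ref{sec:estimate} compares that term with the fidelity. Section~\ref{sec:reverse} proves the sign reversal, and Section~\ref{sec:overall} adds up the errors.

\subsection{The First-Order Part of a Block Trace Norm}\label{sec:first}

Fix $j$ and use the notation of Step 2. Define
\[
  C_g=(tI+A_g^*A_g)^{-1/2}A_g^*,
  \qquad
  T_j(B)=\sqrt t\;\E\norm{C_gGB}_1 .
\]
The singular value decomposition of $A_g$ shows that
\begin{equation}\label{eq:contraction}
  C_g^*C_g=I-t(tI+A_gA_g^*)^{-1}\preceq I .
\end{equation}

\begin{theorem}\label{thm:first}
If $BB^*=\Phi(\zeta)$, then
\[
  T_j(B)\le\alpha\varphi(\Phi_j(\zeta))-\beta\varphi(\pi_j)\le T_j(B)+\frac\eps2 .
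\]
\end{theorem}

\begin{proof}
By \eqref{eq:labelled}, the middle expression equals
\begin{equation}\label{eq:difference}
  \frac{\sqrt t}{\eps}\,\E\bigl(\norm{Q_g}_1-\norm{P_g}_1\bigr).
\end{equation}
Fix $g$ and drop it from $P,Q,W,C$. Let $\Pi=P(P^*P)^{-1}P^*$ be the projector onto the range of $P$, and let $\Pi^\perp=I-\Pi$. Since $P^*P=tI+A_gA_g^*$, equation \eqref{eq:contraction} says that the upper left block of $\Pi^\perp$ is $C^*C$. Hence
\[
  W^*\Pi^\perp W=(CGB)^*(CGB),
  \qquad
  \norm{\Pi^\perp W}_1=\norm{CGB}_1 .
\]

For the lower bound, multiply $Q$ on the left by $\Pi-\Pi^\perp$ and change the sign of its second column block. This preserves the trace norm. The average of the result and $Q$ is $(P\ \ \eps\Pi^\perp W)$, whose two column blocks have orthogonal ranges. Therefore
\[
  \norm Q_1\ge\norm P_1+\eps\norm{CGB}_1 .
\]

For the upper bound, the triangle inequality gives $\norm Q_1\le\norm{\Pi Q}_1+\eps\norm{CGB}_1$. On the range of $P$, the operator $S=PP^*$ satisfies $S\succeq tI$. The concave function $\Tr\sqrt{\,\cdot\,}$ lies below its tangent at $S$. Working on this range, we obtain
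\[
\begin{aligned}
  \norm{\Pi Q}_1
  &=\Tr\sqrt{S+\eps^2\Pi WW^*\Pi}\\
  &\le\Tr\sqrt S+\frac{\eps^2}2\Tr\bigl(S^{-1/2}\Pi WW^*\Pi\bigr)
  \le\norm P_1+\frac{\eps^2}{2\sqrt t}\norm W_2^2 .
\end{aligned}
\]
Substitute both bounds in \eqref{eq:difference} and use $\E\norm{W_g}_2^2=1$.
\end{proof}

\subsection{Estimating the First-Order Part}\label{sec:estimate}

We first show that sketching creates little overlap between nearly orthogonal states. This is the reason for giving $H$ fewer rows than $G$.

\begin{theorem}\label{thm:upper}
The function $T_j$ is a seminorm with $T_j(B)\le\norm B_2$. If $\norm B_2=1$, then
\[
  T_j(B)\le F(\xi,BB^*)+\eps .
\]
\end{theorem}

\begin{proof}
The seminorm property is clear from the definition. Since $\sqrt t\,(tI+A_g^*A_g)^{-1/2}$ is a contraction,
\[
  T_j(B)\le\E\norm{A_g^*GB}_1
  \le\bigl(\E\norm{A_g}_2^2\bigr)^{1/2}\bigl(\E\norm{GB}_2^2\bigr)^{1/2}
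  =\norm B_2 .
\]
For the second claim, write
\[
  A_g^*GB=HA^*B+HA^*(G^*G-I)B .
\]
Every unit vector $v$ has $\E\norm{Hv}\le1$. Applying this to each term of the singular value decomposition of $A^*B$ gives $\E\norm{HA^*B}_1\le\norm{A^*B}_1=F(\xi,BB^*)$. The second summand has at most $1/t$ nonzero singular values. Conditioning on $H$ and using \eqref{eq:sketch-product}, its expected trace norm is at most
\[
  \frac1{\sqrt t}\left(\frac{2t}L\,\E\norm{HA^*}_2^2\right)^{1/2}
  =\sqrt{\frac2L}\le\eps .\qedhere
\]
\end{proof}

When the two states coincide, scale $j$ detects the eigenvalues of $\xi$ of order $2^{-j}$.

\begin{theorem}\label{thm:lower}
$\sum_{j=0}^nT_j(A)\ge1/46$.
\end{theorem}

\begin{proof}
Fix $j$. Suppose that $\xi$ has $r$ eigenvalues in $(t/2,t]$, with sum $p_j$. Then $p_j\le rt\le2$. We show that $T_j(A)\ge p_j/23$, and may assume $r\ge1$.

Let the columns of $U$ and $V$ be the corresponding left and right singular vectors of $A$. Thus $AV=U\Sigma$, where $\Sigma$ is diagonal with entries in $(\sqrt{t/2},\sqrt t\,]$. With $Y=C_gGU$,
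\begin{equation}\label{eq:band}
  \norm{C_gGA}_1\ge\norm{C_gGAV}_1=\norm{Y\Sigma}_1\ge\sqrt{t/2}\,\norm Y_1 .
\end{equation}

We begin with the Frobenius norm of $Y$. Put $Z=(tI+A_g^*A_g)^{1/2}HV$. Then $Y^*Z=U^*G^*GAH^*HV$, so independence of $G$ and $H$ gives
\[
  \E\Tr(Y^*Z)=\Tr\Sigma\ge r\sqrt{t/2}.
\]
Averaging first over $G$, and then using \eqref{eq:sketch-product} for $H$,
\[
\begin{aligned}
  \E\norm Z_2^2
  &=t\,\E\norm{HV}_2^2+\E\norm{AH^*HV}_2^2\\
  &=tr+\norm{AV}_2^2+\E\norm{A(H^*H-I)V}_2^2
  \le tr+tr+2tr .
\end{aligned}
\]
Cauchy--Schwarz now gives $\E\norm Y_2^2\ge(r^2t/2)/(4tr)=r/8$.

To pass to the trace norm, note that $y^2\le y+(y^2-1)_+$ for $y\ge0$. By \eqref{eq:contraction}, $Y^*Y\preceq U^*G^*GU$. Monotonicity of ordered eigenvalues therefore gives
\[
  \norm Y_2^2\le\norm Y_1+\norm{U^*(G^*G-I)U}_1 .
\]
The last matrix is $r\times r$. By \eqref{eq:sketch-product}, its expected trace norm is at most
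\[
  \sqrt r\,\sqrt{2tr^2/L}\le2r/\sqrt L\le r/16 .
\]
Thus $\E\norm Y_1\ge r/16$, and \eqref{eq:band} yields $T_j(A)\ge tr/(16\sqrt2)\ge p_j/23$.

The eigenvalues not counted by any $j\le n$ are at most $2^{-n-1}$ each. There are at most $2^n$ of them, so $\sum_jp_j\ge1/2$.
\end{proof}

\subsection{Reversing the Sign of a Trace Norm}\label{sec:reverse}

For a matrix $X$ with singular values $a_i$, define the head--tail surrogate and the head by
\[
  K_u(X)=\min_{X=U+V}\left\{\norm U_1+\frac{\norm V_2^2}{2u}\right\},
  \qquad
  h_s(X)=\sum_i(a_i-s)_+ .
\]

\begin{lemma}[Head--tail identity]\label{lem:head-tail}
If $X$ has $d$ rows, $\norm X_2=1$, and $0<u\le1$, then
\[
  0\le\norm X_1-K_u(X)\le\frac{du}2,
  \qquad
  uK_u(X)=\frac12-\int_u^1h_s(X)\,ds .
\]
\end{lemma}

\begin{lemma}[Sketching preserves the head]\label{lem:head-sketch}
Let $\norm X_2=1$ and $s>0$. If $G,H$ are independent sketches with $D$ rows each, then
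\[
  s\,\E\abs{h_s(GXH^*)-h_s(X)}\le\frac4{s\sqrt D}.
\]
\end{lemma}

Both proofs are in Appendix~\ref{app:protocol}. Together the lemmas give the result used in Step 3.

\begin{theorem}[Sign reversal]\label{thm:reverse}
Suppose we are given a circuit for an $m$-qubit state $\omega$ and a rational $0<\delta<1$. In time polynomial in the input length and $1/\delta$, one can construct circuits for states $\omega_1,\dots,\omega_J$ and positive numbers $c_*,w_1,\dots,w_J$ such that
\[
  \Bigl|\varphi(\omega)-c_*+\sum_{k=1}^Jw_k\varphi(\omega_k)\Bigr|\le\delta .
\]
The numbers $J,c_*,w_k$ depend only on $m$ and $\delta$, and are at most $\poly(m,1/\delta)$.
\end{theorem}

\begin{proof}
Let $d=2^m$. Before any qubits are discarded, the circuit prepares a vector $\ket X$ with $XX^*=\omega$; we may assume that at least one qubit is discarded. Thus $\varphi(\omega)=\norm X_1/\sqrt d$.

Put $\eta=\delta^2/8$ and $s_k=(1+\eta)^{-k}$. Let $J$ be least with $s_J\le\delta/\sqrt d$, and set $u=s_J$. Then
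\begin{equation}\label{eq:u}
  \delta/2\le u\sqrt d\le\delta,
  \qquad
  J=O\bigl((m+\log(2/\delta))/\delta^2\bigr).
\end{equation}

We first discretize $\mathcal I=\int_u^1h_s(X)\,ds$. Lemma~\ref{lem:head-tail} gives $\mathcal I\le1/2$. Put $\mu_k=s_kh_{s_k}(X)$. Then $\mu_0=0$, and $\mu_k\le1/4$ because $s(a-s)_+\le a^2/4$. Since $h_s$ is nonincreasing in $s$ and $s_{k-1}-s_k=\eta s_k$,
\[
  \frac\eta{1+\eta}\sum_{k=1}^J\mu_{k-1}\le\mathcal I\le\eta\sum_{k=1}^J\mu_k .
\]
It follows that
\begin{equation}\label{eq:riemann}
  0\le\eta\sum_{k=1}^J\mu_k-\mathcal I\le\eta\mathcal I+\eta\mu_J\le\eta .
\end{equation}

Next we express $\mu_k$ through a fidelity. Let $D_k$ be the least power of two with $\ell_k:=s_k^2D_k\ge16J^2$. Then $\ell_k<32J^2$. Take independent sketches $G,H$ with $D_k$ rows, and set
\[
  X_g=GXH^*,\qquad
  M_g=\begin{pmatrix}s_kI&X_g\\X_g^*&s_kI\end{pmatrix},\qquad
  \omega_k=\omega[M].
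\]
By Lemmas~\ref{lem:blocks} and~\ref{lem:sketch}, $M$ is preparable, with $\nu(M)=2(\ell_k+1)$. Each of the $D_k$ singular values $a$ of $X_g$ contributes the eigenvalues $s_k\pm a$ to $M_g$. Hence
\[
  \norm{M_g}_1=2s_kD_k+2h_{s_k}(X_g).
\]
Since $M_g$ has $2D_k$ rows, \eqref{eq:labelled} gives
\[
  \widehat\mu_k:=\sqrt{\ell_k(\ell_k+1)}\;\varphi(\omega_k)-\ell_k=s_k\,\E\,h_{s_k}(X_g).
\]
Lemma~\ref{lem:head-sketch} shows that $\abs{\widehat\mu_k-\mu_k}\le4/\sqrt{\ell_k}\le1/J$. With \eqref{eq:riemann}, this gives $\abs{\mathcal I-\eta\sum_k\widehat\mu_k}\le2\eta$.

Finally, Lemma~\ref{lem:head-tail} and \eqref{eq:u} imply
\[
  \abs{\varphi(\omega)-\frac{\frac12-\eta\sum_k\widehat\mu_k}{u\sqrt d}}
  \le\frac{u\sqrt d}2+\frac{2\eta}{u\sqrt d}
  \le\frac\delta2+\frac{4\eta}\delta=\delta .
\]
This is the claim, with
\[
  c_*=\frac{\frac12+\eta\sum_k\ell_k}{u\sqrt d},
  \qquad
  w_k=\frac{\eta\sqrt{\ell_k(\ell_k+1)}}{u\sqrt d}.
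\]
These numbers are polynomially bounded by \eqref{eq:u}. The circuits have polynomial size because $\log D_k=O(m+\log(2/\delta))$.
\end{proof}

\subsection{Overall Guarantee of the Protocol}\label{sec:overall}

\begin{theorem}\label{thm:reduction}
Steps 1--4 run in polynomial time. The positive numbers $c,R$ depend only on $n$, and $R\le\poly(n)$. With $f=\max_\zeta F(\xi,\Phi(\zeta))$,
\[
\begin{aligned}
  f\ge1-\eps^2/2&\quad\Longrightarrow\quad R\,\varphi(\Lambda)\ge c+0.018,\\
  f\le\eps&\quad\Longrightarrow\quad R\,\varphi(\Lambda)\le c+0.005 .
\end{aligned}
\]
If $\Phi$ is a state, then so is $\Lambda$.
\end{theorem}

\begin{proof}
The number of qubits of $\pi_j$ depends only on $n$ and $j$, and is polynomial in $n$. The claims about $c$, $R$, and the running time therefore follow from Theorem~\ref{thm:reverse} and Lemma~\ref{lem:mix}. If $\Phi$ has no input, then neither does any $\Phi_j$, and hence neither does $\Lambda$.

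Let
\[
  \Delta=\sum_{j=0}^n\bigl(\alpha\varphi(\Phi_j)-\beta\varphi(\pi_j)\bigr).
\]
Recall that $(n+1)\eps=10^{-3}$ and $\beta\delta\le\eps$. Equations \eqref{eq:reversed} and \eqref{eq:lambda} give
\begin{equation}\label{eq:total}
  \abs{R\,\varphi(\Lambda)-c-\Delta}\le0.002 .
\end{equation}

\step{Completeness.}
If $f\ge1-\eps^2/2$, there are $\zeta$ and $B$ with $BB^*=\Phi(\zeta)$ and $\norm{A-B}_2\le\eps$. Use this $\zeta$ at every scale. Theorems~\ref{thm:first}, \ref{thm:upper}, and~\ref{thm:lower} give
\[
  \Delta\ge\sum_jT_j(B)\ge\sum_j\bigl(T_j(A)-\eps\bigr)\ge\frac1{46}-0.001>0.02 .
\]

\step{Soundness.}
Suppose $f\le\eps$. For every $j$ and every input $\zeta$, Theorems~\ref{thm:first} and~\ref{thm:upper} give
\[
  \alpha\varphi(\Phi_j(\zeta))-\beta\varphi(\pi_j)\le f+\eps+\frac\eps2\le\frac{5\eps}2 .
\]
Maximizing separately at each scale yields $\Delta\le0.0025$. Both implications now follow from \eqref{eq:total}.
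\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only $\QIP(2)\subseteq\qq$ needs proof. By Lemmas~\ref{lem:amplify} and~\ref{lem:value}, an instance $x$ of a problem in $\QIP(2)$ yields circuits for $\ket A$ and $\Phi$ such that $f^2\ge1-2^{-|x|}$ on yes-instances and $f^2\le2^{-|x|}$ on no-instances. Pad both registers of $\ket A$ and the output of $\Phi$ with zero qubits, to a common size $n$ that is a fixed polynomial in $|x|$. This does not change $f$.

Since $\eps$ is inverse polynomial in $|x|$, the appropriate hypothesis of Theorem~\ref{thm:reduction} holds for all sufficiently long inputs. The finitely many other inputs are hard-wired. By Lemma~\ref{lem:value}, the verifier in Algorithm~\ref{alg:protocol} has value $\varphi(\Lambda)^2$. Its completeness and soundness thresholds are
\[
  \left(\frac{c+0.018}R\right)^2
  \qquad\text{and}\qquad
  \left(\frac{c+0.005}R\right)^2 .
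\]
They are efficiently computable from $|x|$ and differ by at least $\gamma=(0.013/R)^2$, an inverse polynomial.

Compile the verifier's final unitary to the fixed gate set with operator-norm error at most $\gamma/8$, up to a global phase. Each acceptance probability changes by at most $\gamma/4$, so a gap of $\gamma/2$ remains. Lemma~\ref{lem:amplify} places the problem in $\qq$.
\end{proof}

\section{Containment and Hardness}\label{sec:consequences}

We use three facts from Watrous~\cite{Wat02}. The class $\QSZK$ is closed under complement. It is contained in $\QIP(2)$. Each instance $x$ of one of its problems can be mapped efficiently to circuits for two states whose trace distance is at most $2^{-|x|}$ on yes-instances and at least $1-2^{-|x|}$ on no-instances.

\begin{theorem}
$\QSZK\subseteq\qq\cap\coqq$.
\end{theorem}

\begin{proof}
A problem in $\QSZK$ and its complement both lie in $\QIP(2)$. Apply Theorem~\ref{thm:main} to each.
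\end{proof}

In the problem \textsc{MaxOutQEA}, the input is a circuit for a channel $\Phi$ and an integer $k$. One must decide whether the largest von Neumann entropy of an output of $\Phi$ is at least $k+1$ or at most $k-1$.

\begin{theorem}
\textnormal{\textsc{MaxOutQEA}} is $\QIP(2)$-complete under polynomial-time many-one reductions.
\end{theorem}

\begin{proof}
It is complete for $\qq$ under these reductions~\cite{KLN19}, so Theorem~\ref{thm:main} applies.
\end{proof}

\begin{theorem}
The following problem is $\QSZK$-hard under polynomial-time many-one reductions: given a circuit for a state $\omega$, a rational $a$, and an integer $q$ in unary, decide whether $\varphi(\omega)\ge a+1/q$ or $\varphi(\omega)\le a$.
\end{theorem}

\begin{proof}
Take the two states $\xi,\sigma$ from the third fact, with trace distance $\tau$, and pad their circuits as before. The Fuchs--van de Graaf inequalities~\cite{Wat18} give $1-\tau\le F(\xi,\sigma)\le\sqrt{1-\tau^2}$. For long inputs, Theorem~\ref{thm:reduction} therefore applies with $\Phi=\sigma$, and it returns a state $\omega=\Lambda$. Choose a rational $a$ between $(c+0.005)/R$ and $(c+0.008)/R$, and an integer $q$ between $100R$ and $100R+2$.
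\end{proof}

\section{Conclusion}\label{sec:conclusion}

Halves of EPR pairs are as good a question as any other in a two-message quantum interactive proof. The main analytic step is Theorem~\ref{thm:reverse}, which uses a head--tail decomposition to turn an upper bound on a trace norm into lower bounds on other trace norms. The argument relies on the verifier keeping quantum information. It does not decide whether classical public coins suffice, that is, whether $\QIP(2)=\mathsf{QAM}$. It also leaves open whether two messages are as powerful as three.

\appendix

\section{Missing Proofs in Section~\ref{sec:prelim}}\label{app:prelim}

\subsection{Proof of Lemma~\ref{lem:value}}

\begin{proof}
Let $W$ be the isometry that appends the designated zero qubits and applies $U^*$. The accepting projector is $WW^*$. Purify the prover using a sufficiently large private register $\mathsf P$. The states it can produce are exactly the purifications $v$ of $\xi$ on $\mathsf{VM'P}$. Such a state is accepted with probability
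\[
  \norm{(W^*\otimes I)v}^2=\max_{\norm z=1}\abs{\langle(W\otimes I)z,v\rangle}^2 .
\]
The vector $(W\otimes I)z$ purifies $\Phi(\zeta)$, where $\zeta=\Tr_{\mathsf P}\proj z$ ranges over all input states. Maximizing over $v$ by Uhlmann's theorem proves the formula.

A circuit for $\Lambda$ appends zero ancillas, applies a unitary, and discards an environment. Let $U$ be the inverse of that unitary, and designate the ancillas. Let $\mathsf V$ be the output register and $\mathsf M'$ the environment. Starting from EPR pairs makes $\xi$ maximally mixed, so the value is $\varphi(\Lambda)^2$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:mix}}

\begin{proof}
Appending maximally mixed qubits does not change $\varphi$, so assume that all outputs have the same dimension $d$. Choose $q=r+O(\log(2K))$ and a probability vector $(p_k)$ of multiples of $2^{-q}$ with $\sum_k\abs{p_k-w_k/R}\le2^{-r}$. Partition $\{0,1\}^q$ into intervals of lengths $2^qp_k$, and let $k(y)$ index the interval containing $y$.

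The channel $\Lambda$ has one input register for each $\Phi_k$. It samples a uniform $y$, applies $\Phi_{k(y)}$ to register $k(y)$, and outputs the result together with $y$. If an input $\zeta$ has marginals $\zeta_k$, then
\[
  \varphi(\Lambda(\zeta))
  =\frac1{\sqrt{2^qd}}\sum_y2^{-q/2}\Tr\sqrt{\Phi_{k(y)}(\zeta_{k(y)})}
  =\sum_kp_k\varphi(\Phi_k(\zeta_k)).
\]
The marginals can be chosen independently, so $\varphi(\Lambda)=\sum_kp_k\varphi(\Phi_k)$. The claim follows because $0\le\varphi\le1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:blocks}}

\begin{proof}
For the identity, prepare a uniform superposition of labels and EPR pairs between the row and column registers. For the adjoint, conjugate every gate and swap the row and column registers. For padding, append zero qubits to the row register.

For a block matrix $M=(M^{ab})$, we have $\nu(M)=\sum_{a,b}\nu(M^{ab})$. Prepare
\[
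  \sum_{a,b}\sqrt{\nu(M^{ab})/\nu(M)}\;\ket a\ket b
\]
and, controlled on $(a,b)$, run the circuit for $M^{ab}$ on common label, row, and column registers. Regard $a$ as part of the row index and $b$ as part of the column index.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:sketch}}

\begin{proof}
Write $N=2^n$ and $D=2^k$. A label consists of three independent uniform choices: a polynomial of degree at most three over $\mathbb F_{2^n}$, a linear map $h:\mathbb F_2^n\to\mathbb F_2^k$, and a string $z\in\mathbb F_2^n$. Let $b(x)$ be the first bit of the polynomial's value at $x$, and set
\[
  G\ket x=\chi_x\ket{h(x)},\qquad \chi_x=(-1)^{b(x)+z\cdot x}.
\]
The signs are uniform, four-wise independent, and independent of $h$.

The matrix $E=G^*G-I$ is symmetric with zero diagonal. For $x\ne y$, its entry is $E_{xy}=\chi_x\chi_y\mathbf 1\{h(x)=h(y)\}$. The entries with $x<y$ are therefore centered and uncorrelated, each with variance $1/D$. Hence $\E\,G^*G=I$ and
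\[
  \E\abs{\Tr(WE)}^2=\frac1D\sum_{x<y}\abs{W_{xy}+W_{yx}}^2\le\frac2D\norm W_2^2 .
\]
Take $W$ to be a column of $Z$ times a row of $Y$. Summing over all columns and rows gives \eqref{eq:sketch-product}.

To implement the isometry on $\ket x$, prepare the polynomial and $h$ in uniform superposition. Apply the phase $(-1)^{b(x)}$, write $h(x)$ into a new register, and uncompute the workspace. Hadamard gates then turn $\ket x$ into $N^{-1/2}\sum_z(-1)^{z\cdot x}\ket z$, which supplies the last part of the label.
\end{proof}

\section{Missing Proofs in Section~\ref{sec:protocol}}\label{app:protocol}

\subsection{Proof of Lemma~\ref{lem:head-tail}}

\begin{proof}
Let $\psi(a)=\bigl(a^2-(a-u)_+^2\bigr)/(2u)$. This equals $a^2/(2u)$ for $a\le u$ and $a-u/2$ for $a\ge u$. Splitting each singular value as $(a_i-u)_++\min\{a_i,u\}$ shows that $K_u(X)\le\sum_i\psi(a_i)$.

Conversely, every contraction $Y$ and every splitting $X=U+V$ satisfy
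\[
  \norm U_1+\frac{\norm V_2^2}{2u}\ge\operatorname{Re}\Tr(Y^*X)-\frac u2\norm Y_2^2 .
\]
Give $Y$ the singular vectors of $X$ and the singular values $\min\{1,a_i/u\}$. The right side becomes $\sum_i\psi(a_i)$, so $K_u(X)=\sum_i\psi(a_i)$.

The first claim follows from $0\le a-\psi(a)\le u/2$, since there are at most $d$ singular values. The second follows from $\sum_ia_i^2=1$ and the identity $(a-u)_+^2=2\int_u^1(a-s)_+\,ds$ for $0\le a\le1$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:head-sketch}}

\begin{proof}
We treat one sketch at a time. Fix a matrix $Y$, and put $Y'=YH^*$. Let $\lambda_i$ and $\lambda_i'$ be the ordered eigenvalues of $YY^*$ and $Y'(Y')^*$. The Hoffman--Wielandt inequality for Hermitian matrices~\cite{Bha97} gives
\[
  \sum_i(\lambda_i-\lambda_i')^2\le\norm{Y(H^*H-I)Y^*}_2^2 .
\]
The function $\lambda\mapsto s(\sqrt\lambda-s)_+$ is $\frac12$-Lipschitz and vanishes on $[0,s^2]$. At most $(\norm Y_2^2+\norm{Y'}_2^2)/s^2$ indices have $\max\{\lambda_i,\lambda_i'\}>s^2$. Cauchy--Schwarz over these indices gives
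\[
  s\abs{h_s(Y')-h_s(Y)}
  \le\frac1{2s}\bigl(\norm Y_2^2+\norm{Y'}_2^2\bigr)^{1/2}\norm{Y(H^*H-I)Y^*}_2 .
\]
Take expectations and apply Cauchy--Schwarz again. Using $\E\norm{Y'}_2^2=\norm Y_2^2$ and \eqref{eq:sketch-product}, we obtain
\begin{equation}\label{eq:one-side}
  s\,\E\abs{h_s(YH^*)-h_s(Y)}\le\frac{\norm Y_2^3}{s\sqrt D}.
\end{equation}

Apply \eqref{eq:one-side} first to $Y=X$. Then condition on $H$ and apply it to $Y=(XH^*)^*$ with the sketch $G$; taking adjoints does not change $h_s$. The total error is at most $(1+\E\norm{XH^*}_2^3)/(s\sqrt D)$. By \eqref{eq:sketch-trace},
\[
  \E\norm{XH^*}_2^4=1+\E\abs{\Tr\bigl(X^*X(H^*H-I)\bigr)}^2\le1+\frac2D\le3 .
\]
Thus $\E\norm{XH^*}_2^3\le3^{3/4}<3$, which proves the lemma.
\end{proof}

\end{document}
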